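\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Spherical symmetry and arbitrary bounded data]
{Global Entropy Solutions to Spherically Symmetric Isentropic Gas Dynamics
with Arbitrary Bounded Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study spherically symmetric solutions of the isentropic Euler equations in
$\R^N$, $N\ge2$, for every adiabatic exponent $\gamma>1$. For arbitrary bounded
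initial data, with no restriction on the sign of the velocity, the vacuum or
the total energy, we construct a global entropy solution on the whole space
which is bounded away from the origin. More precisely,
$|u|+\rho^\theta\le CM(1+Mt/|\vec x|)^\alpha$, where $M$ bounds the data,
$\theta=\frac{\gamma-1}2$ and $\alpha=(N-1)\theta/(1+\sqrt\theta)^2$. The
estimate holds for every bounded entropy solution outside a solid ball, with a
constant independent of its radius. The main point is to control the waves
reflected from the centre, which we do by a maximum principle whose control
functions depend on the enclosed mass and momentum. The exponent in the a priori
estimate is optimal for $1<\gamma<1+\frac2N$, and for all $1<\gamma\le3$ in two
and three dimensions.
\end{abstract}

\maketitle

\section{Introduction}

The motion of an isentropic gas in $\R^N$, $N\ge2$, is described by
\begin{equation}\label{euler}
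\rho_t+\nabla\cdot\vec m=0,\qquad
\vec m_t+\nabla\cdot\Big(\frac{\vec m\otimes\vec m}{\rho}\Big)+\nabla p=0,
\end{equation}
with density $\rho$, momentum $\vec m$ and pressure
$p=\frac{\theta^2}{\gamma}\rho^\gamma$, where $\gamma>1$ and
$\theta=\frac{\gamma-1}2$. Put $x=|\vec x|$ and $n=N-1$. For flows of the form
$\rho=\rho(x,t)$, $\vec m=\rho u(x,t)\,\vec x/x$, the system becomes
\begin{equation}\label{radial}
\rho_t+(\rho u)_x=-\frac nx\rho u,\qquad
(\rho u)_t+(\rho u^2+p)_x=-\frac nx\rho u^2 .
\end{equation}
We consider \eqref{radial} outside a solid ball of radius $\delta>0$, on which
$\rho u=0$, and on the whole space. We set $u=0$ where $\rho=0$, and write
\[
\sigma=\rho^\theta,\qquad w=u+\sigma,\qquad z=u-\sigma .
\]

In one dimension the region $\{w\le M,\ z\ge-M\}$ is invariant, and compensated
compactness gives bounded entropy solutions for all bounded data. This is due
to DiPerna \cite{DiPerna}, Ding, Chen and Luo \cite{DCL}, Lions, Perthame and
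Tadmor \cite{LPT}, and Lions, Perthame and Souganidis \cite{LPS}. For
\eqref{radial} the source terms amplify incoming waves, and bounded solutions
can become unbounded at the origin in finite time; see Jenssen and Tsikkou
\cite{JT}, Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}, and
Buckmaster, Cao-Labora and G\'omez-Serrano \cite{BCG}.

The existence theory has developed along two lines. The first gives pointwise
bounds, but excludes either the origin or incoming flow. Exterior problems were
treated by Chen and Glimm \cite{CG} and Tsuge \cite{Tsuge06}; see also Lu
\cite{Lu}. Chen \cite{Chen97} included the origin for outgoing data, $z_0\ge0$.
The work closest to ours is that of Huang, Li and Yuan \cite{HLY}. For
$1<\gamma\le3$ they constructed solutions in $x>1$, bounded uniformly in time,
when $z_0\ge-Mx^{-\alpha}$, where
\begin{equation}\label{alpha}
\alpha=\frac{n\theta}{(1+\sqrt\theta)^2}.
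\end{equation}
Their theorem including the origin again requires $z_0\ge0$.

The second line allows both the origin and incoming flow, but gives only
integral bounds. Finite-energy solutions were constructed by LeFloch and
Westdickenberg \cite{LW}, Chen and Perepelitsa \cite{CP}, and Chen and Schrecker
\cite{CS}. Chen and Wang \cite{CW} treated data of finite energy relative to a
constant state of positive density. These theorems do not cover all bounded
data, and they do not say whether the solution is bounded anywhere after an
implosion. To our knowledge both questions have remained open. In this paper we
construct, for all bounded data, a global solution whose amplitude can be
infinite only at the origin, and we bound it there by a power of $x$.

To define solutions, let $\av{\cdot}$ be the average over $s\in(-1,1)$ with
respect to the probability measure proportional to $(1-s^2)^\lambda ds$,
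$\lambda=\frac{3-\gamma}{2(\gamma-1)}$. For $g\in C^2(\R)$ put $v=u+\sigma s$ and
\[
\eta_g=\rho\av{g(v)},\qquad q_g=\rho\av{(u+\theta\sigma s)g(v)},\qquad
\zeta_g=\rho\av{g(v)+\theta\sigma sg'(v)} .
\]
The $(\eta_g,q_g)$ are the weak entropy pairs, and $\eta_g$ is convex in
$(\rho,\rho u)$ when $g$ is convex \cite{LPT}. The entropy inequality for
\eqref{radial} reads
\begin{equation}\label{entropy}
\iint\Big(\eta_g\varphi_t+q_g\varphi_x-\frac{nu}x\zeta_g\varphi\Big)dxdt
+\int\eta_g(\rho_0,u_0)\varphi(x,0)\,dx\ge0 .
\end{equation}

\begin{definition}\label{def1}
Let $\delta\ge0$ and $0<T\le\infty$. A \emph{bounded entropy solution} on
$(\delta,\infty)\times[0,T)$ is a measurable pair $(\rho,u)$, $\rho\ge0$, bounded
for $t\le T'$ whenever $T'<T$, with the following properties.
\begin{enumerate}
\item Inequality \eqref{entropy} holds for all convex $g\in C^2$ and all
Lipschitz $\varphi\ge0$ with compact support in $(\delta,\infty)\times[0,T)$.
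\item If $\delta>0$ and $g$ is also even, it holds for $\varphi\ge0$ with compact
support in $[\delta,\infty)\times[0,T)$.
\end{enumerate}
\end{definition}

The choices $g=\pm1,\pm v$ give \eqref{radial}. Condition (2) is the wall
condition; for $g=\pm1$ it says that no mass crosses $x=\delta$.

Our assumption on the data is that, for some $M>0$ and $\ell\in(0,\infty]$,
\begin{equation}\label{data}
\rho_0\ge0,\qquad |u_0|+\rho_0^\theta\le M,\qquad z_0\ge-M(\ell/x)^\alpha .
\end{equation}
For $\ell=\infty$ the last condition is void, so \emph{all bounded data are
allowed}. Set
\[
\Psi(x,t)=M\Big(1+\frac{\min\{Mt,\ell\}}x\Big)^\alpha .
\]

\begin{theorem}[Excluding the origin]\label{thm1}
Let $N\ge2$, $\gamma>1$, $\delta>0$, and assume \eqref{data} for $x>\delta$. Then
there is a bounded entropy solution on $(\delta,\infty)\times[0,\infty)$. Every
bounded entropy solution with these data satisfies
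\begin{equation}\label{main}
|u|+\rho^\theta\le C\Psi(x,t)\quad\text{a.e.},
\end{equation}
where $C$ depends only on $N$ and $\gamma$. The one-sided estimate
\begin{equation}\label{inward}
z\ge-C\Psi(x,t)\quad\text{a.e.}
\end{equation}
holds also for every bounded entropy solution with $\delta=0$.
\end{theorem}

\begin{remark}
The choice $\ell=1$ covers the data of \cite[Theorem 1.1]{HLY}. It gives a bound
uniform in time, now for all $\gamma>1$ and for every solution. The essential
gain is that $C$ does not depend on $\delta$.
\end{remark}

\begin{definition}\label{def2}
A \emph{global entropy solution on $\R^N$} is a pair $(\rho,u)$, $\rho\ge0$,
locally bounded in $(0,\infty)\times[0,\infty)$, which satisfies condition (1) of
Definition \ref{def1} with $\delta=0$, $T=\infty$, and has two further
properties. Its mass and energy in each ball are locally bounded in time, and
$(\rho,\rho u\,\vec x/x)$ solves the Cauchy problem for \eqref{euler} in the sense
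of distributions on $\R^N\times[0,\infty)$, the origin included.
\end{definition}

\begin{theorem}[Including the origin]\label{thm2}
Let $N\ge2$, $\gamma>1$, and assume \eqref{data} for $x>0$. Then there is a global
entropy solution on $\R^N$ satisfying \eqref{main}. In particular, for arbitrary
data with $|u_0|+\rho_0^\theta\le M$,
\[
|u(x,t)|+\rho(x,t)^\theta\le C(N,\gamma)\,M\Big(1+\frac{Mt}x\Big)^\alpha
\quad\text{a.e.}
\]
\end{theorem}

\begin{remark}
If $\ell<\infty$, the bound is uniform in time. The second theorem of \cite{HLY}
also treats outgoing data growing at infinity and gives their rate of vanishing
at the origin. That information is not contained in Theorem \ref{thm2}.
\end{remark}

\begin{theorem}[Optimality]\label{thm3}
Suppose that $1<\gamma<1+\frac2N$, or that $N\in\{2,3\}$ and $1<\gamma\le3$. For
every $\alpha'<\alpha$ there is a bounded entropy solution on
$(0,\infty)\times[0,1)$, with bounded data, such that $x^{\alpha'}z$ is not
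essentially bounded below on $(0,1)\times(0,1)$. Hence $\alpha$ cannot be lowered
in \eqref{inward}.
\end{theorem}

\begin{remark}
Theorem \ref{thm3} concerns the a priori estimate; we do not address uniqueness.
We do not determine the best exponent for the remaining pairs $(N,\gamma)$. The
examples are self-similar. For $\gamma<1+\frac2N$ they are taken from
\cite{MRRS}, whose critical speed $r_+$ equals $1+\alpha$. The others are
collapsing cavities. Such flows go back to Hunter \cite{Hunter} and Lazarus
\cite{Lazarus}, and Kim \cite{Kim} recently constructed profiles of this type.
We give a direct construction for the parameters we need.
\end{remark}

The lower bound for $z$ rests on the algebraic fact behind \eqref{alpha}, which
is due to \cite{HLY}. It gives $w\le C\Psi(\delta,t)$, a bound that degenerates as
$\delta\to0$. The difficulty is that an outgoing wave need not decay: near the
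vacuum it keeps its amplitude. We use the following alternative. Look backward
from a given time at smaller and smaller balls. As long as they contain very
little mass, incoming waves are not amplified, so no strong wave is reflected.
At the first scale where the mass is not so small, the energy is comparable to
the mass. This gas therefore stays near the centre, and a strong outgoing wave
would have to overtake it. That would take more momentum than is available.

Both halves of the alternative are proved with control functions containing the
enclosed mass or momentum. Riemann invariants modified by spatial integrals were
used by Tsuge \cite{Tsuge23} in one dimension. Our maximum principle for entropy
solutions is a variable-level version of the kinetic proof of invariant regions
in \cite{LPT}. The choice of scale is in the spirit of $\eps$-regularity theory
\cite{CKN}.

Section \ref{prelim} contains the preliminaries and the maximum principle.
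Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in Sections
\ref{exterior}, \ref{whole} and \ref{sharp}.

\section{Preliminaries and Formulations}\label{prelim}

The eigenvalues of \eqref{radial} are $\lambda_1=u-\theta\sigma$ and
$\lambda_2=u+\theta\sigma$. Write $D_i=\partial_t+\lambda_i\partial_x$. Smooth
solutions satisfy $D_1z=-D_2w=n\theta u\sigma/x$, and
$|u|+\sigma=\max\{w,-z\}$. Since $\av{s^2}=\theta/\gamma$, the choice $g=v^2/2$
gives the energy pair
\[
\eta^*=\rho\Big(\frac{u^2}2+\frac{\theta}{2\gamma}\sigma^2\Big),\qquad
q^*=u(\eta^*+p)=u\zeta_g .
\]
Unless stated otherwise, $C$ and $c$ are positive constants depending only on
$N$ and $\gamma$. The letters $L,L_0$ denote constants that may depend on
everything, including $\delta$ and the solution. They never enter the final
estimates.

Let $(\rho,u)$ be a bounded entropy solution with $\delta>0$. All integrals in $x$
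are over $x>\delta$. For Lipschitz $\omega\ge0$ with bounded support in $x$,
\begin{align}
\frac d{dt}\int\rho\,\omega\,x^ndx&=\int\rho(\omega_t+u\omega_x)x^ndx,\label{mass}\\
\frac d{dt}\int\eta^*\omega\,x^ndx&\le\int(\eta^*\omega_t+q^*\omega_x)x^ndx,\label{energy}\\
\frac d{dt}\int\rho u\,\omega\,x^ndx&\ge
\int\Big(\rho u\omega_t+(\rho u^2+p)\omega_x+\frac{np}x\omega\Big)x^ndx.\label{momentum}
\end{align}
These hold in integrated form between almost all times, and from $t=0$. For
\eqref{momentum}, use the test function $\omega x^n\min\{1,(x-\delta)/h\}$. The
additional term is nonnegative and bounded as $h\to0$.

Define the enclosed mass, momentum and energy by
\[
(\M,\I,\E)(x,t)=\int_\delta^x(\rho,\rho u,\eta^*)(y,t)\,y^ndy,
\]
and let them vanish for $x\le\delta$. Then $\M$ and $\I$ have locally Lipschitz
representatives, with $\M_t=-\rho ux^n$ and $\I_t\ge-(\rho u^2+p)x^n$. Hence,
almost everywhere,
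\begin{equation}\label{potentials}
-D_1\M=D_2\M=\theta\sigma\rho x^n,\qquad
D_2\I\ge\theta\sigma\rho x^n\Big(u-\frac\theta\gamma\sigma\Big).
\end{equation}

Suppose that $z=-\psi$ and $-x\psi_x=b\psi$. Then $x\lambda_1\psi_x+n\theta u\sigma$
equals
\[
F_b=b\psi\big(\psi-(1-\theta)\sigma\big)+n\theta\sigma(\sigma-\psi).
\]
This expression is affine in $b$. With $a=\frac{n\theta}{1+\theta}$ we have
\begin{equation}\label{forms}
\begin{gathered}
F_\alpha=\alpha\big(\psi-(1+\sqrt\theta)\sigma\big)^2,\qquad
F_a=a\big((\psi-\sigma)^2+\theta\sigma^2\big),\\
F_0\ge-n\theta\min\{\psi^2/4,\ \sigma\psi\}.
\end{gathered}
\end{equation}

\begin{lemma}[Maximum principle]\label{mp}
Let $(\rho,u)$ be a bounded entropy solution and $Q=(x_1,x_2)\times(t_1,t_2)$,
where $\delta\le x_1<x_2\le\infty$ and $0\le t_1<t_2<T$. Let $\phi,\psi\ge0$ be
bounded and Lipschitz on $\overline Q$, and put $d=\max\{w-\phi,-z-\psi,0\}$.
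Assume that, for some $L_0$:
\begin{description}
\item[(C1)] $xD_2\phi+n\theta u\sigma\ge-L_0xd$ a.e.\ on $\{w>\phi\}$.
\item[(C2)] $xD_1\psi+n\theta u\sigma\ge-L_0xd$ a.e.\ on $\{z<-\psi\}$.
\item[(C3)] Either $d=0$ a.e.\ near $t=t_1$, or $t_1=0$, $w_0\le\phi(\cdot,0)$ and
$z_0\ge-\psi(\cdot,0)$. If $x_2<\infty$, then $d=0$ a.e.\ near $x=x_2$. Either
$d=0$ a.e.\ near $x=x_1$, or $x_1=\delta>0$ and $\phi=\psi$ on $x=x_1$.
\end{description}
Then $d=0$ a.e.\ in $Q$.
\end{lemma}

\begin{proof}
Put
\begin{align*}
G&=(v-\phi)_+^5+(-v-\psi)_+^5\\
&=20\int_0^\infty\big[(v-k)_+^3(k-\phi)_++(-v-k)_+^3(k-\psi)_+\big]dk .
\end{align*}
For $\varphi\ge0$, apply \eqref{entropy} to $g=(v-k)_+^3$ with test function
$\varphi_1=(k-\phi)_+\varphi$, and to $g=(-v-k)_+^3$ with
$\varphi_2=(k-\psi)_+\varphi$, and add. If $\phi=\psi$ on the wall, the sum is
valid even when $\varphi$ does not vanish there. Indeed, we may use the even sum
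of the two functions $g$ with $\min\{\varphi_1,\varphi_2\}$, and the remaining
test functions vanish on the wall.

Now integrate in $k$. With $H=\rho\av G$ and $J=\rho\av{(u+\theta\sigma s)G}$ we
obtain, in the weak sense and with no contribution from the wall,
\begin{align*}
H_t+J_x\le-\frac{nu}xH
&-5\rho\Big\langle(v-\phi)_+^4\Big[\phi_t+(u+\theta\sigma s)\phi_x
+\frac{n\theta}xu\sigma s\Big]\Big\rangle\\
&-5\rho\Big\langle(-v-\psi)_+^4\Big[\psi_t+(u+\theta\sigma s)\psi_x
-\frac{n\theta}xu\sigma s\Big]\Big\rangle .
\end{align*}
By (C3), $1/x$ is bounded on $\{d>0\}$. If $v>\phi$, then $\sigma(1-s)=w-v<d$. The
first square bracket therefore differs from its value at $s=1$ by at most $Ld$,
and by (C1) it is at least $-Ld$. The second is treated in the same way at
$s=-1$, using (C2).

For $\sigma>0$ let $\nu(h)$ be the probability of $\{\sigma(1-s)<h\}$. It is
comparable to $\min\{1,h/\sigma\}^{\lambda+1}$. By the symmetry in $s$,
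\[
d\,\av{(v-\phi)_+^4+(-v-\psi)_+^4}\le2d^5\nu(d)\le C(d/2)^5\nu(d/2)\le C\av G .
\]
Thus $H_t+J_x\le LH$, and also $|J|\le LH$. By (C3) and Gronwall's inequality for
$\int He^{-x}dx$, we get $H=0$. So $d=0$ where $\rho>0$. Where $\rho=0$ we have
$w=z=0$, and again $d=0$.
\end{proof}

We quote two compactness results. Murat's lemma \cite{Murat} implies that a
sequence bounded in $W^{-1,\infty}_{loc}$ is precompact in $H^{-1}_{loc}$ if it is
the sum of a sequence of locally bounded measures and a sequence precompact in
$H^{-1}_{loc}$. The second result holds for all $\gamma>1$.

\begin{lemma}[\cite{DiPerna,DCL,LPT,LPS}]\label{cc}
Let $|u_k|+\rho_k^\theta$ be locally uniformly bounded in an open subset of
$\R^2$. Suppose that
$\partial_t\eta_g(\rho_k,u_k)+\partial_xq_g(\rho_k,u_k)$ is precompact in
$H^{-1}_{loc}$ for every $g\in C^2$. Then a subsequence of $(\rho_k,\rho_ku_k)$
converges almost everywhere.
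\end{lemma}

When $|u|$ is bounded, $\eta_g$, $q_g$ and $u\zeta_g$ are continuous functions of
$(\rho,\rho u)$ up to the vacuum. They therefore converge along such a
subsequence.

\section{Proof of Theorem \ref{thm1}}\label{exterior}

\subsection{Estimate of incoming waves}

\begin{proposition}\label{propin}
Under \eqref{data}, every bounded entropy solution with $\delta\ge0$ satisfies
\eqref{inward}. If $\delta>0$, it also satisfies $w\le C\Psi(\delta,t)$.
\end{proposition}

\begin{proof}
Let $\delta>0$, and let $\psi$ be one of the functions
\[
M\max\{1+\xi,2\xi\}^\alpha\quad\text{with }\xi=\frac{\kappa Mt}x,
\qquad\qquad M\Big(\frac{\max\{\ell,\delta\}}x\Big)^\alpha .
\]
Here $\kappa=2^{\alpha-1}n\theta/\alpha$, and the second function is used only if
$\ell<\infty$. Take $\phi=\psi(\delta,t)$. Then (C3) holds on
$(\delta,\infty)\times(0,t_2)$.

We have $\phi\ge\psi$ and $\phi_t\ge0$. Where $w>\phi$,
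$2u=w+z\ge\phi-\psi-d\ge-d$, which gives (C1).

Where $z<-\psi$, replacing $u$ by $\sigma-\psi$ costs at most $Ld$. So (C2) follows
from $x\psi_t+F_b\ge0$, where $b=-x\psi_x/\psi$. For the second function, and for
the first when $\xi>1$, we have $b=\alpha$ and $\psi_t\ge0$. When $\xi<1$, we have
$0\le b\le\alpha$, and \eqref{forms} gives
\[
x\psi_t\ge\alpha\kappa2^{-1-\alpha}\psi^2=\frac{n\theta}4\psi^2\ge-F_b .
\]
Lemma \ref{mp} applies to both functions, and their minimum is at most $C\Psi$.

If $\delta=0$, replace $t$ by $t+h$ in the first function. Take for $\phi$ a
constant $L>M+\sup_{t<t_2}(|u|+\sigma)$, and replace $\psi$ by $\min\{\psi,L\}$.
Then $d=0$ near $x=0$, (C1) is void, and (C2) is unchanged. Let $h\to0$.
\end{proof}

The next proposition says that an outgoing wave is at most a fixed multiple of
the incoming bound at the same radius. Its proof occupies Subsections
\ref{small}--\ref{out}.

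\begin{proposition}\label{propout}
There are $\eps_0\in(0,1)$ and $K$, depending only on $N$ and $\gamma$, with the
following property. If a bounded entropy solution with $\delta>0$ satisfies
\begin{equation}\label{normal}
|u_0|+\rho_0^\theta\le\eps_0,\qquad z\ge-\eps_0x^{-\alpha}
\qquad\text{for }x<2,\ 0<t<T,
\end{equation}
then $w\le K$ a.e.\ for $\frac16<x<\frac13$, $0<t<T$.
\end{proposition}

\subsection{Incoming waves in a region of small mass}\label{small}

Assume \eqref{normal} and, as we may, $\delta<\frac13$. The constant $\eps_0$ will
be chosen last, and no other constant depends on it.

\begin{lemma}\label{lemmass}
$\M(1,t)\le C\eps_0^{1/\theta}$ for all $t<T$.
\end{lemma}

\begin{proof}
Let $f(t)=\int\rho(2-x)_+x^ndx$ and $\psi=\eps_0x^{-\alpha}$. For $x<2$,
\[
-\rho u\le\rho(\psi-\sigma)\le-\eps_0\rho+(\psi+\eps_0)^{1+1/\theta}.
\]
Since $\alpha(1+1/\theta)<n$, \eqref{mass} gives
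$f'\le-\frac{\eps_0}2f+C\eps_0^{1+1/\theta}$. Finally $f(0)\le C\eps_0^{1/\theta}$
and $\M(1,t)\le f(t)$.
\end{proof}

Fix $j=\max\{2,1/a\}$ and $P=jN$. For $0<R\le\frac14$ and $0<\tau<T$ we say that
$\mathcal H(R,\tau)$ holds if
\begin{equation}\label{H}
\M(x,t)\le\max\{x,\ R,\ \tau-t-R\}^P\qquad\text{for }x\le1,\ 0\le t\le\tau .
\end{equation}
Write $r=r(t)=R+\tau-t$. Then \eqref{H} implies $\M\le(x+r)^P$.

\begin{lemma}\label{lemin}
If $\mathcal H(R,\tau)$ holds, then
\[
z\ge-C\big(1+(r^j/x)^a\big)\qquad\text{a.e.\ for }x<1,\ 0<t<\tau .
\]
\end{lemma}

\begin{proof}
On $[\delta,1]\times[0,\tau]$ define
\begin{gather*}
\beta=\Big(\frac{r^j}x\Big)^a+x^{(j-1)a},\qquad
\chi=2+\Big(\frac{r^j}x\Big)^a-\frac{x^{(j-1)a}}{j-1},\\
\Theta=\frac{(x+r)^j}x,\qquad k=\frac{\Theta^a}{(x+r)^P}.
\end{gather*}
Then
\[
-x\chi_x=a\beta,\quad \max\{1,\beta\}\le\chi\le2+\beta,\quad
c\beta\le\Theta^a\le C\beta,\quad x^Nk=\Theta^{a-N}.
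\]
Since $ja\ge1$, we have $x|\chi_t|=ja\,x^{1-a}r^{ja-1}\le ja\,\Theta^a$. Also
$x|k_x|+x|k_t|\le Ck$ and $k\M\le\Theta^a$. Hence
\[
x|\chi_t|+(k+x|k_x|+x|k_t|)\M\le C\beta .
\]
We use the control function
\[
\psi=A(\chi-\eps_1k\M),
\]
with $\eps_1$ small and then $A$ large. Put
\[
b=\frac{a\beta+\eps_1xk_x\M}{\chi-\eps_1k\M}
=\frac{a\beta}\chi\big(1+O(\eps_1)\big).
\]
By \eqref{potentials}, a.e.\ on $\{z<-\psi\}$,
\begin{equation}\label{key}
xD_1\psi+n\theta u\sigma\ge
F_b+\theta\eps_1A\,\Theta^{a-N}\sigma^{1+1/\theta}-CA\beta-Ld .
\end{equation}

The quadratic form $F_a$ is positive definite. So there is $\eps_2\in(0,a)$ with
$F_b\ge c\psi^2$ for $|b-a|\le\eps_2$. Fix $\eps_1$ small and $\beta_0$ large so that
\[
\tfrac12A\chi\le\psi\le A\chi,\qquad \frac{a\beta}{2\chi}\le b\le a+\eps_2,\qquad
b\ge a-\eps_2\ \text{ if }\beta\ge\beta_0 .
\]
If $b\ge a-\eps_2$, then $F_b\ge cA^2\chi^2\ge cA^2\beta$. If $b<a-\eps_2$, then
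$\beta$, $\chi$ and $\Theta$ are bounded by a constant. In this case
\eqref{forms} and Young's inequality give
\[
F_b\ge\frac baF_a-n\theta\sigma\psi\ge cA^2\beta-CA\sigma
\ge\frac c2A^2\beta-CA^{1-1/\theta}\beta^{-1/\theta}\sigma^{1+1/\theta}.
\]
Here $\beta^{-1/\theta}\le C\Theta^{-a/\theta}=C\Theta^{a-N+1}\le C\Theta^{a-N}$. In
both cases the right side of \eqref{key} is at least $-Ld$ once $A=A(N,\gamma)$ is
large. This is (C2).

Take $\phi=\psi(\delta,t)+L(x-\delta)$, with $L$ so large that $\phi\ge\psi$. Where
$w>\phi$ we have $u\ge-d/2$. With $\theta_0=\min\{1,\theta\}$, it follows that
\[
\lambda_2=\theta_0w+(1-\theta_0)u+(\theta-\theta_0)\sigma\ge\tfrac12(\theta_0A-d).
\]
So (C1) holds if $L\theta_0A\ge2\sup|\psi_t|$. Finally, (C3) holds by
\eqref{normal} if $A\ge2^{\alpha+1}$ and $L$ is large. Lemma \ref{mp} gives
$z\ge-\psi\ge-A\chi$.
\end{proof}

In particular, $\mathcal H(R,\tau)$ gives a constant $B=B(N,\gamma)\ge1$ such that
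\begin{equation}\label{B}
z\ge-B\qquad\text{a.e.\ for }R<x<1,\ \tau-2R<t<\tau .
\end{equation}
Here and below, time intervals are intersected with $[0,T)$.

\subsection{Local energy estimate}

Let $\omega_0(y)=\min\{1,(2-y)_+\}$.

\begin{lemma}\label{lemenergy}
If $\mathcal H(R,\tau)$ holds and $R\le y\le\frac12$, then $\E(y,t)\le Cy^P$ for
a.e.\ $t\in(\tau-2R,\tau)$.
\end{lemma}

\begin{proof}
Let $\omega=\omega_0(x/y)$ and
\[
E=\int\eta^*\omega\,x^ndx,\qquad W=\int\rho u\,x\omega\,x^ndx,\qquad f=E-W/y .
\]
By \eqref{energy}, and by \eqref{momentum} with weight $x\omega$,
\begin{align*}
E'&\le-\frac1y\int_y^{2y}q^*x^ndx,\\
W'&\ge\int(\rho u^2+Np)\omega x^ndx-2\int_y^{2y}(\rho u^2+p)x^ndx
\ge cE-C_1\int_y^{2y}\eta^*x^ndx .
\end{align*}
On $y<x<2y$, Lemma \ref{lemin} gives $z\ge-\psi$ with
$\psi=C(1+r/y)^{ja}\ge1$. If $u\ge C_1$, then $q^*\ge C_1\eta^*$. If $u<C_1$, then
$|u|+\sigma\le C\psi$. In either case $C_1\eta^*-q^*\le C\psi^3\rho$. Moreover
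$2|u|\le u^2/4+4$, so
\[
|W|/y\le\tfrac12E+4\M(2y,t).
\]
Using $\M(2y,t)\le(2y+r)^P$ and putting $P'=P+3ja$, we obtain
\[
f'\le-\frac cyf+Cy^{P-1}(1+r/y)^{P'}\qquad\text{for }0<t<\tau .
\]
By \eqref{normal}, $f(0)\le C\M(2y,0)\le Cy^P(1+r(0)/y)^{P'}$. Since $r'=-1$,
integration gives $f(t)\le Cy^P(1+r(t)/y)^{P'}$. For $t>\tau-2R$ we have
$r\le3y$, and $\E(y,t)\le E\le2f+8\M(2y,t)\le Cy^P$.
\end{proof}

The next lemma shows that a mass of the critical size cannot leave quickly.

\begin{lemma}\label{lemstay}
There is $\Lambda=\Lambda(N,\gamma)\ge2$ with the following property. Suppose that
$\Lambda R\le\frac16$, that $\mathcal H(R,\tau)$ holds, and that
$\M(R,t')>(R/2)^P$ for some $t'\in[\tau-2R,\tau)$. Then
\[
\M(\Lambda R,t)\ge\mu:=\tfrac12(R/2)^P\qquad\text{for all $t<\tau$ close to $\tau$}.
\]
\end{lemma}

\begin{proof}
By the continuity of $\M$, we may move $t'$ slightly so that Lemma
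\ref{lemenergy} with $y=2R$, and the integrated form of \eqref{energy}, hold at
$t'$. Let $V\ge(1+\theta)B$ and $\Lambda=2+2V$. Put
\[
\omega=\omega_0\Big(\frac{x-V(t-t')}R\Big),\qquad
f(t)=\int\Big(\frac{V^2}2\rho-\eta^*\Big)\omega\,x^ndx,\qquad t'\le t<\tau .
\]
By \eqref{mass} and \eqref{energy},
\[
f'\ge\frac12\int\rho\Big[(V-u)^2(V+u)-\frac\theta\gamma\sigma^2(V-\gamma u)\Big]
|\omega_x|\,x^ndx .
\]
We claim that the bracket is nonnegative where $\omega_x\ne0$. There \eqref{B}
gives $\sigma\le u+B\le V+u$. The claim is clear if $u\ge V/\gamma$. Otherwise it
suffices to show that
\[
(V-u)^2\ge\frac\theta\gamma\sigma(V-\gamma u).
\]
If $0\le u<V/\gamma$, this follows from $V-u\ge2\theta V/\gamma$, $\sigma\le2V$ and
$V-\gamma u\le V-u$. If $u<0$, it follows from $\theta\sigma\le\theta B\le V-u$ and
$V-\gamma u\le\gamma(V-u)$. Thus $f$ is nondecreasing.

Now $f(t')\ge V^2\mu-C(2R)^P$, with $C$ independent of $V$. Fix $V$ so large that
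$f(t')\ge V^2\mu/2$. Since $\omega$ vanishes for $x\ge\Lambda R$, we have
$f(t)\le\frac{V^2}2\M(\Lambda R,t)$, and the lemma follows.
\end{proof}

\subsection{Estimate of outgoing waves}\label{out}

\begin{proof}[Proof of Proposition \ref{propout}]
Let $R_0=1/(6\Lambda)$. By Lemma \ref{lemmass} we can fix $\eps_0$ so that
$\M(1,t)\le R_0^P$. Then $\mathcal H(R_0,\tau)$ holds for every $\tau$. We prove the
following statement for $R=2^{-i}R_0$, $i\ge0$.

\smallskip
$(S_R)$ \emph{If $\mathcal H(R,\tau)$ holds, there is $h>0$ such that $w\le K$ a.e.\
in the part of $(\Lambda R,2\Lambda R)\times(\tau-h,\tau)$ where $x>\delta$.}
\smallskip

If each point $\tau$ of an interval is the right end of an open interval
$(\tau-h,\tau)$, then countably many of these cover all but a countable subset of
the given interval. So $(S_{R_0})$ implies the proposition.

We argue by induction from small $R$ to large $R$. The statement is void if
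$2\Lambda R\le\delta$. Assume therefore that $2\Lambda R>\delta$ and that $(S_{R/2})$
and $\mathcal H(R,\tau)$ hold. Put $t_1=\max\{0,\tau-R/2\}$. We shall apply Lemma
\ref{mp} on $Q=(x_1,3\Lambda R)\times(t_1,\tau)$ with
\begin{equation}\label{barrier}
\phi=\psi=K+L\Big[\Big(x-\frac K3\Big(t-\tau+\frac R2\Big)\Big)_+
+(x-2\Lambda R)_++Z\Big].
\end{equation}
The edge $x_1$ and the Lipschitz function $Z\ge0$ are chosen below.

Take $K>12\Lambda$. For $x<2\Lambda R$ and $t$ close to $\tau$ we then have
$\phi=K+LZ$. For $L$ large, $\phi$ exceeds $\sup_Q(|u|+\sigma)$ near $x=3\Lambda R$,
and also near $t=t_1$ if $t_1>0$. If $t_1=0$, the data satisfy (C3) by
\eqref{normal}. So in (C3) only the left edge remains to be checked, and this is
automatic when $x_1=\delta$.

Suppose we know that
\begin{equation}\label{need}
z\ge-K/3\quad\text{and}\quad D_2Z\ge0\qquad\text{a.e.\ on }\{d>0\}.
\end{equation}
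Then (C2) is void. Where $w>\phi$ we have $\lambda_2\ge u\ge K/3$, so $D_2\phi\ge0$
and (C1) holds. It remains to arrange \eqref{need} and the left edge, with $Z=0$
on the set considered in $(S_R)$.

\smallskip\noindent
\emph{Case 1: $\mathcal H(R/2,\tau')$ holds for all $\tau'\in(t_1,\tau)$.} Take
$x_1=\max\{\delta,\Lambda R/2\}$ and $Z=0$. By \eqref{B}, condition \eqref{need}
holds if $K\ge3B$. If $x_1>\delta$, then $(S_{R/2})$ and the covering remark give
$w\le K$ a.e.\ in $(\Lambda R/2,\Lambda R)\times(t_1,\tau)$. So $d=0$ near $x=x_1$,
and $(S_R)$ follows.

\smallskip\noindent
\emph{Case 2: $\mathcal H(R/2,\tau')$ fails for some $\tau'\in(t_1,\tau)$.} Then there
are $x'\le1$ and $t'\le\tau'$ with
\[
\max\{x',R/2,\tau'-t'-R/2\}^P<\M(x',t')\le\max\{x',R,\tau-t'-R\}^P .
\]
Since $\tau'-R/2\ge\tau-R$, the maximum on the right must equal $R$. Thus $x'\le R$,
$t'\ge\tau-2R$ and $\M(R,t')>(R/2)^P$. Lemma \ref{lemstay} applies.

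Take $x_1=\delta$. By \eqref{H}, Lemma \ref{lemenergy} and the Cauchy--Schwarz
inequality,
\[
|\I|\le(2\M\E)^{1/2}\le C_2R^P\qquad\text{in }Q,
\]
where $C_2=C_2(N,\gamma)$. For $0<\eps_3\le1$, H\"older's inequality and $P=jN$ give
\[
\M(\eps_3R^j,t)\le C\,\E(R,t)^{1/\gamma}(\eps_3R^j)^{N(1-1/\gamma)}
\le C\eps_3^{N(1-1/\gamma)}R^P\qquad(t_1<t<\tau).
\]
Fix $\eps_3$ so that the right side is at most $\mu/4$. By Lemma \ref{lemin} there
is $B_1=B_1(N,\gamma)\ge B$ with
\begin{equation}\label{B1}
z\ge-B_1\qquad\text{a.e.\ in }Q\cap\{x>\eps_3R^j\}.
\end{equation}
The number $\kappa_1=8C_2R^P/\mu$ depends only on $N$ and $\gamma$. Define
\[
Y=\kappa_1\M-\I,\qquad Z=(5C_2R^P-Y)_+ .
\]
For $x\le\eps_3R^j$ we have $Y\le3C_2R^P$, so $d=0$ there when $L$ is large.
Therefore $z\ge-B_1$ a.e.\ on $\{d>0\}$.

Fix $K>\max\{12\Lambda,\ 3B_1+4\kappa_1\}$. On $\{d>0\}$ we then have $w>K$, hence
$u\ge(K-B_1)/2$, and also $\sigma\le u+B_1$. As $\theta/\gamma<\frac12$,
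\[
u-\frac\theta\gamma\sigma\ge\frac{u-B_1}2\ge\frac{K-3B_1}4\ge\kappa_1 .
\]
By \eqref{potentials}, $D_2Y\le0$ there, and \eqref{need} holds. So $w\le\phi$ in
$Q$. For $x\ge\Lambda R$ and $t$ close to $\tau$, Lemma \ref{lemstay} gives
$Y\ge\kappa_1\mu-C_2R^P=7C_2R^P$, and thus $Z=0$. This proves $(S_R)$.
\end{proof}

\begin{proof}[Proof of \eqref{main}]
Fix $X>0$ and $t_*<T$. For $x<2X$ and $t<t_*$, Proposition \ref{propin} gives
\[
z\ge-C\Psi(x,t_*)\ge-C_3\Psi(X,t_*)(X/x)^\alpha,\qquad C_3\ge1 .
\]
Let $V=C_3\Psi(X,t_*)/\eps_0$. The functions $V^{-1}(\sigma,u)(Xx,Xt/V)$ define a
bounded entropy solution with wall at $\delta/X$. It satisfies \eqref{normal} up
to time $Vt_*/X$, because $M\le\Psi$. By Proposition \ref{propout},
\[
w\le KV\le C\Psi(x,t_*)\qquad\text{a.e.\ for }X/6<x<X/3,\ t<t_* .
\]
Letting $X$ and $t_*$ run through the rationals, we get $w\le C\Psi$ a.e. Together
with \eqref{inward}, this is \eqref{main}.
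\end{proof}

\subsection{$H^{-1}_{loc}$ compactness and entropy solution}

Because of Proposition \ref{propin}, only local existence is needed. Put
$y=x-\delta$, and extend $\rho_0$ evenly and $m_0=\rho_0u_0$ oddly to $y\in\R$. Let
$\varkappa^\eps$ be a symmetric mollification of
$n\operatorname{sgn}(y)/(\delta+|y|)$. Consider
\begin{equation}\label{viscous}
\rho_t+m_y=-\varkappa^\eps m+\eps\rho_{yy},\qquad
m_t+\Big(\frac{m^2}\rho+p\Big)_y=-\varkappa^\eps\frac{m^2}\rho+\eps m_{yy},
\end{equation}
with a symmetric mollification of $(\rho_0+\eps,m_0)$ as data. For small $\eps$
these data satisfy $|u|+\sigma\le3M$.

As long as the solution is smooth and $\rho>0$, the pairs $(f,\lambda_*)=(w,\lambda_2)$
and $(-z,\lambda_1)$ satisfy
\[
f_t+\Big(\lambda_*-2\eps\frac{\rho_y}\rho\Big)f_y
\le\eps f_{yy}+\frac{n\theta}{4\delta}|w^2-z^2| .
\]
The parabolic maximum principle gives $|u|+\sigma\le6M$ for $t\le T_0=c\delta/M$.
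As in \cite{HLY}, the function $e=\ln\rho$ satisfies
\[
e_t-\eps e_{yy}\ge-\frac{u^2}{4\eps}-\varkappa^\eps u-u_y,
\]
so Duhamel's formula bounds $\rho$ from below for fixed $\eps$. Hence the local
smooth solution $U=(\rho,m)$ of \eqref{viscous} extends to $[0,T_0]$. By
uniqueness, $\rho$ is even and $m$ is odd.

For $g\in C^2$,
\begin{equation}\label{viscent}
\partial_t\eta_g+\partial_yq_g+\varkappa^\eps u\zeta_g
=\eps\partial_{yy}\eta_g-\eps U_y^\top\nabla^2\eta_g\,U_y .
\end{equation}
The choice $g=v^2/2$ shows that $\eps(\rho^{\gamma-2}\rho_y^2+\rho u_y^2)$ is bounded
in $L^1_{loc}$. For general $g$ the functions $Lv^2\pm g$ are convex on the range
of $v$, so the last term in \eqref{viscent} is bounded in $L^1_{loc}$ as well.

Next, $\eps\rho_y\to0$ in $L^2_{loc}$. To see this, multiply the first equation of
\eqref{viscous} by $(\min\{\rho,h\}-h)\varphi$, where $\varphi\ge0$ is a smooth
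cutoff. This gives
\[
\eps\iint_{\rho<h}\rho_y^2\varphi\le Lh^2+Lh\iint_{\rho<h}|\rho_y|\varphi,
\qquad\text{so}\qquad \eps^2\iint_{\rho<h}\rho_y^2\varphi\le Lh^2 .
\]
On $\{\rho\ge h\}$ the energy bound gives $\eps^2\iint\rho_y^2\varphi\le L(h)\eps$.
Let $\eps\to0$ and then $h\to0$. Since
$|\partial_y\eta_g|\le L(|\rho_y|+\rho|u_y|)$, we conclude that
$\eps\partial_{yy}\eta_g\to0$ in $H^{-1}_{loc}$.

By Murat's lemma and Lemma \ref{cc}, a subsequence converges a.e. By
\eqref{viscent}, the limit satisfies the entropy inequalities on the whole line.
Restricting to $y>0$ gives condition (1) of Definition \ref{def1}. Taking $g$ and
the test function even gives condition (2).

Finally, fix $T<\infty$. By Proposition \ref{propin}, any bounded entropy solution
on $[0,T_1)$ with $T_1\le T$ satisfies $|u|+\sigma\le M_T:=C\Psi(\delta,T)$. Choose
a Lebesgue point of $t\mapsto(\rho,\rho u)(t)\in L^1_{loc}$ close to $T_1$, and
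restart the construction there. The inequalities \eqref{entropy} on the two time
intervals add up, so the result is again a bounded entropy solution. Each step
advances by at least $c\delta/(2M_T)$. We thus reach every $T$, and Theorem
\ref{thm1} is proved.\qed

\section{Proof of Theorem \ref{thm2}}\label{whole}

\subsection{$H^{-1}_{loc}$ compactness}

Let $(\rho^\delta,u^\delta)$ be the solution of Theorem \ref{thm1} with the data
restricted to $x>\delta$. By \eqref{main}, these solutions are bounded on compact
subsets of $(0,\infty)\times[0,\infty)$, uniformly in $\delta$. For convex $g$, the
distribution
\[
\partial_t\eta_g+\partial_xq_g+\frac{nu^\delta}x\zeta_g
\]
is nonpositive. Testing it with a cutoff shows that it is a locally bounded
measure, uniformly in $\delta$. On bounded sets every $g\in C^2$ is a difference of
convex $C^2$ functions. Murat's lemma and Lemma \ref{cc} therefore give a sequence
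$\delta\to0$ along which $(\rho^\delta,\rho^\delta u^\delta)$ converges a.e. The limit
$(\rho,\rho u)$ satisfies \eqref{main}, and it satisfies \eqref{entropy} for test
functions supported in $x>0$.

\subsection{Entropy solution}

Apply \eqref{energy} to $(\rho^\delta,u^\delta)$ with $\omega=\omega_0(x/y)$. The flux
is taken over $y<x<2y$, where \eqref{main} bounds it. By Fatou's lemma,
\begin{equation}\label{locen}
\operatorname*{ess\,sup}_{0<t<T}\int_0^y\eta^*(\rho,u)\,x^ndx<\infty
\qquad\text{for all }y,T<\infty .
\end{equation}
The mass in a ball is bounded by \eqref{main}, since $\alpha/\theta<N$.

Let $\Phi$ be a smooth scalar test function on $\R^N\times[0,\infty)$, and
$\vec\Phi$ a vector one. Let $\varphi$ and $\tilde\varphi$ be the means of $\Phi$ and
$\vec\Phi\cdot\vec x/x$ over the sphere of radius $x$. Note that
$|\tilde\varphi|\le Lx$. The weak form of \eqref{euler} is the weak form of
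\eqref{radial} tested with $x^n\varphi$ and $x^n\tilde\varphi$. It holds after these
functions are multiplied by $1-\omega_0(x/h)$.

In the mass equation, the derivative of this cutoff contributes at most
\[
\frac Lh\int_0^T\!\!\int_h^{2h}\rho|u|\,x^ndxdt\le Lh^{\,n-\alpha(1+1/\theta)} .
\]
This tends to zero, because
$\alpha(1+1/\theta)=n(1+\theta)/(1+\sqrt\theta)^2<n$. In the momentum equation it
contributes at most $L\int_0^T\int_h^{2h}\eta^*x^ndxdt$, which tends to zero by
\eqref{locen}. The other terms converge by dominated convergence. Hence
\eqref{euler} holds across the origin, and Theorem \ref{thm2} is proved.\qed

\section{Proof of Theorem \ref{thm3}}\label{sharp}

The notation of this section is independent of that of Section \ref{exterior}. In
both cases of the theorem $\theta\le1$. Let $\alpha'<\beta<\alpha$, with $\beta$ close
to $\alpha$, and put $r=1+\beta$. We look for solutions
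\[
u=-\frac{xW(\xi)}{r(1-t)},\qquad \theta\sigma=\frac{xS(\xi)}{r(1-t)},\qquad
\xi=\ln x-\frac1r\ln(1-t).
\]
Set
\[
A=W+S/\theta,\quad B=W-S/\theta,\quad D=W+S-1,\quad E=1-W+S .
\]
The equations for $z$ and $w$ become
\begin{equation}\label{ode}
A'=-A+\frac{\beta A-nWS}D,\qquad B'=-B-\frac{\beta B+nWS}E .
\end{equation}

It suffices to find a flow, bounded for $t\le T'<1$, which is smooth off finitely
many curves $\xi=\mathrm{const}$, has $(\rho,\rho u)$ continuous, and has $D=0$,
$S>0$ at some $\xi_1$. Indeed, such a flow satisfies \eqref{entropy} with equality,
since the entropy pairs are continuous across the curves. On the curve
$\xi=\xi_1$ we have $A\ge1$, so $-z$ is a positive multiple of $x^{-\beta}$. As
$t\to1$ this curve tends to the origin, and $x^{\alpha'}z\to-\infty$.

\subsection{The case $\gamma<1+\frac2N$}

We quote \cite[Lemma 1.1]{MRRS}, in which $d=N$ and $\ell=1/\theta>N$. Let
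\[
\frac{N+1/\theta}{1/\theta+\sqrt N}<r<1+\alpha ;
\]
this interval is not empty. Then there is a continuous self-similar solution that
is smooth at the centre and off one sonic value $\xi_1$, where $D=0$ and $S>0$,
and that vanishes at spatial infinity. This is the required flow.

\subsection{The case $N\in\{2,3\}$, $1+\frac2N\le\gamma\le3$}

Put $y=\sqrt\theta\in[N^{-1/2},1]$ and $S_*=y/(1+y)$. Then
$\alpha=nS_*^2\le\frac12$. On the line $D=0$,
\[
\beta A-nWS=n(S-S_*)^2-(\alpha-\beta)A .
\]
This has a first positive zero $S_\beta<S_*$, and $S_\beta\to S_*$ as
$\beta\to\alpha$. Let $\mathsf P$ be the point $(W,S)=(1-S_\beta,S_\beta)$, and let
\[
\mathcal R=\{0<D<\tfrac15,\ 0<S<S_\beta,\ W<1\}.
\]
For $\beta=\alpha$, system \eqref{ode} reads
\begin{equation}\label{odecrit}
A'=-rA+\alpha\frac{(W-S/y)^2}D,\qquad B'=-rB-\alpha\frac{(W+S/y)^2}E,
\end{equation}
with $r=1+\alpha\ge3\alpha$. For $\beta$ close to $\alpha$ we have the following
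five facts.

(a) \emph{$D'<0$ on the edge $D=\frac15$ of $\mathcal R$.} For $\beta=\alpha$ we have
$0\le W-S/y\le\frac45$ there. Since $D'=\frac{1+\theta}2A'+\frac{1-\theta}2B'$,
\eqref{odecrit} gives $D'\le-\frac65r+\frac{16}5\alpha<0$. The strict inequality
persists for $\beta$ near $\alpha$.

(b) \emph{$S'<0$ on $S=S_\beta$, $0\le W\le\frac65-S_\beta$, $D\neq0$.} On this line
$A'=-A+\beta-nS_\beta$, so $S'=\frac\theta2(A'-B')$ extends continuously to $D=0$
and is continuous in $\beta$. For $\beta=\alpha$ we have $W-S/y=D\le\frac15$,
$0\le W+S/y\le\frac{2.4}{1+y}$ and $E\ge\frac{1.44y}{1+y}$; the last bound uses
$y\ge3^{-1/2}$. Hence
\[
\frac{S'}{S_*}=-r+\frac\alpha2y(1+y)\Big(D+\frac{(W+S/y)^2}E\Big)
\le-r+2.2\alpha<0 .
\]

(c) \emph{On $W=1$, $S>0$ we have $W'=-1+\beta/\theta-n<0$.}

(d) \emph{$\beta A-nWS>0$ for $0<S<S_\beta$, $0\le W\le1-S$.} Indeed, it is affine in
$W$ and positive at both ends. So the segment $D=0$, $0<S<S_\beta$ repels from
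both sides, and $A'\le-A$ when $D<0$, $W\ge0$, $0<S<S_\beta$.

(e) \emph{$B'$ is bounded above by a negative constant in $\mathcal R$.} There
$W>1-S\ge\frac12$ and $E<2S$. If $B\ge0$, then $B'\le-n/4$. If $B<0$, replacing
$\beta$ by $\alpha$ increases $B'$, so
\[
B'\le\Gamma(S):=-(1+\alpha)\Big(1-S-\frac S\theta\Big)
-\alpha\frac{(1-S+S/y)^2}{2S}.
\]
The function $\Gamma$ is strictly increasing on $(0,S_*]$, and
$\Gamma(S_*)=\frac{1-N\theta}{y(1+y)^2}\le0$. Thus $B'\le\Gamma(S_\beta)<0$.

\smallskip\noindent
\emph{From the cavity to $\mathsf P$.} Put $V=1-W$ and $Z=S^2$, and change the
parameter by $d\xi=(Z-V^2)d\tau$. Then \eqref{ode} becomes a polynomial system
whose linear part at $V=Z=0$ is
\[
\dot V=-\beta V+(N-\beta/\theta)Z,\qquad \dot Z=2\theta\beta Z .
\]
This is a saddle. On its unstable manifold
$V=\frac{N-\beta/\theta}{\gamma\beta}Z+o(Z)$, so the branch $Z>0$ enters
$\mathcal R$. It starts at a finite value $\xi_0$, because $Z$ decays exponentially
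as $\tau\to-\infty$. By (a)--(c) it cannot cross the regular edges of $\mathcal R$.
By (e), $B$ decreases and the trajectory exists only up to a finite value $\xi_1$.
Its limit points lie on $D=0$, where $B$ is injective, so it has a limit. By (d)
and $B<1$, this limit is $\mathsf P$. We put $\rho=0$ for $\xi<\xi_0$.

\smallskip\noindent
\emph{From $\mathsf P$ to infinity.} For small $h>0$ consider the triangle
\[
\{S<S_\beta,\ B<B(\mathsf P),\ A>A(\mathsf P)-h\}.
\]
Its closure meets $D=0$ only at the vertex $\mathsf P$, and $D<0$ elsewhere. By (b),
and by (e) and the continuity of $B'$ at $\mathsf P$, the flow enters transversally
through the two sides adjacent to $\mathsf P$.

Follow the trajectories from the third side backward. By (d), $A$ increases at
least exponentially along them. So in finite $\xi$ each one either leaves through
one of the two sides or tends to $\mathsf P$. The two sets of starting points that
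leave are disjoint, relatively open and nonempty. By connectedness, some
trajectory tends to $\mathsf P$. We translate it so that this happens at $\xi_1$,
and follow it forward.

While $W>0$ it stays in $\{D<0,\ 0<S<S_\beta\}$. This follows from (b) and (d): it
cannot return to $\mathsf P$, since $A$ decreases, and it cannot approach $(1,0)$,
since $B'<0$ whenever $B>0$. In this region $A'\le-A$. If it reaches $W=0$, then
$W'=\frac{\beta S^2}{\theta(S^2-1)}<0$, and $W$ stays negative afterwards. Then
$\beta B+nWS<0$, so $(-B)'\le-(-B)$. Hence the trajectory is global, and
\[
|W|+S/\theta=\max\{A,-B\}\le Le^{-\xi}.
\]

Joining the two trajectories at $\xi_1$ gives a flow with $(\rho,\rho u)$ continuous
and $|u|+\sigma\le L(1-t)^{1/r-1}$. It has all the required properties, and Theorem
\ref{thm3} is proved.\qed

\begin{thebibliography}{99}

\bibitem{BCG} T. Buckmaster, G. Cao-Labora and J. G\'omez-Serrano, Smooth
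imploding solutions for 3D compressible fluids, Forum Math. Pi 13 (2025).

\bibitem{CKN} L. Caffarelli, R. Kohn and L. Nirenberg, Partial regularity of
suitable weak solutions of the Navier--Stokes equations, Comm. Pure Appl. Math.
35 (1982).

\bibitem{Chen97} G.-Q. Chen, Remarks on spherically symmetric solutions of the
compressible Euler equations, Proc. Roy. Soc. Edinburgh Sect. A 127 (1997).

\bibitem{CG} G.-Q. Chen and J. Glimm, Global solutions to the compressible Euler
equations with geometrical structure, Comm. Math. Phys. 180 (1996).

\bibitem{CP} G.-Q. Chen and M. Perepelitsa, Vanishing viscosity solutions of the
compressible Euler equations with spherical symmetry and large initial data,
Comm. Math. Phys. 338 (2015); arXiv:1409.7854.

\bibitem{CS} G.-Q. Chen and M. Schrecker, Vanishing viscosity approach to the
compressible Euler equations for transonic nozzle and spherically symmetric
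flows, Arch. Ration. Mech. Anal. 229 (2018); arXiv:1711.03626.

\bibitem{CW} G.-Q. Chen and Y. Wang, Global solutions of the compressible Euler
equations with large initial data of spherical symmetry and positive far-field
density, Arch. Ration. Mech. Anal. 243 (2022); arXiv:2005.13725.

\bibitem{DCL} X. Ding, G.-Q. Chen and P. Luo, Convergence of the Lax--Friedrichs
scheme for isentropic gas dynamics I, II, Acta Math. Sci. 5 (1985); G.-Q. Chen,
part III, ibid. 6 (1986).

\bibitem{DiPerna} R. J. DiPerna, Convergence of the viscosity method for
isentropic gas dynamics, Comm. Math. Phys. 91 (1983).

\bibitem{HLY} F. Huang, T. Li and D. Yuan, Global entropy solutions to
multi-dimensional isentropic gas dynamics with spherical symmetry, Nonlinearity
32 (2019); arXiv:1711.04430.

\bibitem{Hunter} C. Hunter, On the collapse of an empty cavity in water, J. Fluid
Mech. 8 (1960).

\bibitem{JT} H. K. Jenssen and C. Tsikkou, Amplitude blowup in radial isentropic
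Euler flow, SIAM J. Appl. Math. 80 (2020).

\bibitem{Kim} J. Kim, On smooth self similar solution to compressible Euler
equation with physical vacuum, arXiv:2608.30443.

\bibitem{Lazarus} R. B. Lazarus, Self-similar solutions for converging shocks and
collapsing cavities, SIAM J. Numer. Anal. 18 (1981).

\bibitem{LW} P. G. LeFloch and M. Westdickenberg, Finite energy solutions to the
isentropic Euler equations with geometric effects, J. Math. Pures Appl. 88
(2007); arXiv:0812.2688.

\bibitem{LPS} P.-L. Lions, B. Perthame and P. E. Souganidis, Existence and
stability of entropy solutions for the hyperbolic systems of isentropic gas
dynamics in Eulerian and Lagrangian coordinates, Comm. Pure Appl. Math. 49 (1996).

\bibitem{LPT} P.-L. Lions, B. Perthame and E. Tadmor, Kinetic formulation of the
isentropic gas dynamics and $p$-systems, Comm. Math. Phys. 163 (1994).

\bibitem{Lu} Y.-G. Lu, Global existence of solutions to resonant system of
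isentropic gas dynamics, Nonlinear Anal. Real World Appl. 12 (2011).

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, On smooth
self-similar solutions to the compressible Euler equations, arXiv:1912.10998.

\bibitem{Murat} F. Murat, L'injection du c\^one positif de $H^{-1}$ dans
$W^{-1,q}$ est compacte pour tout $q<2$, J. Math. Pures Appl. 60 (1981).

\bibitem{Tsuge06} N. Tsuge, Global $L^\infty$ solutions of the compressible Euler
equations with spherical symmetry, J. Math. Kyoto Univ. 46 (2006), 457--524.

\bibitem{Tsuge23} N. Tsuge, Decay of solutions of isentropic gas dynamics for
large data, arXiv:2301.01022.

\end{thebibliography}

\end{document}
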